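\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pom}{{\p\Om}}
\newcommand{\bom}{{\overline\Om}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Dimension-free global regularity]
{Dimension-free global regularity for the Monge-Amp\`ere equation with natural boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global $C^{2,\beta}$ estimate, with exponent and constant independent of the dimension, for the equation $\det D^2u=f/g(Du)$ with boundary condition $Du(\Om)=\Om^*$ in high dimensions. The domains are uniformly convex with $C^{2,1}$ boundaries, and $\log f$, $\log g$ are H\"older continuous. We also show that no such estimate holds if uniform convexity is relaxed to convexity, or if the boundaries are only $C^{1,1}$.
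\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity in high dimensions of the convex solution to the Monge-Amp\`ere equation
\begin{equation}\label{MA}
\det D^2u=\frac{f(x)}{g(Du)}\quad\text{in }\Om
\end{equation}
with the natural boundary condition
\begin{equation}\label{BC}
Du(\Om)=\Om^*.
\end{equation}
Here $f=e^{-V}$ and $g=e^{-W}$ are probability densities on bounded convex domains $\Om,\Om^*\subset\R^n$. By Brenier's theorem \cite{Br}, $Du$ is the optimal transport map from $f$ to $g$ for the quadratic cost.

In a fixed dimension the problem is well understood. For uniformly convex domains, globally smooth solutions were obtained by Delano\"e \cite{D} and Urbas \cite{U}. Caffarelli \cite{C96} proved the global $C^{2,\alpha'}$ estimate, with some $\alpha'\in(0,\alpha)$, for $C^\alpha$ densities and uniformly convex $C^2$ domains. Chen, Liu and Wang \cite{CLW} proved the $C^{2,\alpha}$ estimate for convex $C^{1,1}$ domains, and Collins and Tong \cite{CT} for convex $C^{1,\alpha}$ domains. For $W^{2,p}$ estimates on arbitrary convex domains see \cite{SY,CT,CLiW}. The constants in all these results depend on $n$, usually through a compactness argument. In the applications to machine learning mentioned in \cite{CLW}, however, $n$ is very large. The lack of control on the constants is also a known obstacle in the statistical estimation of transport maps \cite{HR,MBNW}.

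Dimension-free estimates go back to Caffarelli's contraction theorem \cite{C00}. It has been extended in many directions \cite{Ko,AF,G1}, and recently to Lipschitz perturbations of $V$ and $W$ by Gw\'o\'zd\'z \cite{G2}. These are bounds on $Du$ or $D^2u$ for a source density which is positive on all of $\R^n$. They do not apply to a source with boundary, and they do not give the continuity of $D^2u$.

We show that the global Schauder estimate itself is dimension-free. Fix $\kappa\ge1$ and $\alpha\in(0,1)$, and let $\|\cdot\|$ denote the operator norm. We assume that $\Om=\{h<0\}$, where $h(0)=\min h=-1$ and
\begin{equation}\label{dom}
\kappa^{-1}I\le D^2h\le\kappa I,\qquad \|D^2h(x)-D^2h(x')\|\le\kappa|x-x'|\quad\text{in }\R^n,
\end{equation}
and that $\Om^*=\{h^*<0\}$ for a function $h^*$ with the same properties. On the densities we assume only a bound for the H\"older seminorms,
\begin{equation}\label{den}
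[V]_{C^\alpha(\Om)}\le\kappa,\qquad [W]_{C^\alpha(\Om^*)}\le\kappa .
\end{equation}

\begin{theorem}\label{main}
There are constants $C$ and $n_0$, depending only on $\kappa$ and $\alpha$, with the following property. If $n\ge n_0$ and \eqref{dom}, \eqref{den} hold, then the convex solution to \eqref{MA}, \eqref{BC} satisfies
\[
C^{-1}I\le D^2u\le CI,\qquad \|D^2u(x)-D^2u(x')\|\le C|x-x'|^{\beta}\quad\forall\,x,x'\in\bom,
\]
where $\beta=10^{-5}\alpha^2$.
\end{theorem}

The finitely many dimensions $n<n_0$ belong to the theory recalled above. The two hypotheses that \cite{CLW} removed in a fixed dimension, namely uniform convexity and smoothness beyond $C^{1,1}$, are both needed here.

\begin{theorem}\label{examples}
Let $f$ and $g$ be constant.
\begin{itemize}
\item[(i)] If $\Om=B_{\sqrt2}$ and $\Om^*=\{(|y_1|-1)_+^4+\frac12\sum_{i\ge2}y_i^2<1\}$, then $\sup_\Om\|D^2u\|\ge\sqrt{n/6}$.
\item[(ii)] There are domains $\Om,\Om^*\subset\R^n$, $n\ge3$, defined by $C^{1,1}$ functions with minimum $-1$ at $0$ and $I\le D^2h,\,D^2h^*\le35I$, such that $\sup_\Om\|D^2u\|\to\infty$ as $n\to\infty$.
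\end{itemize}
\end{theorem}

Local arguments bound the H\"older seminorm of $D^2u$ by a power of $n$, so they are useful only at distances below a negative power of $n$. The main work is to control $D^2u$ at all larger distances.

\begin{lemma}\label{key}
Under the hypotheses of Theorem \ref{main}, we have $C^{-1}I\le D^2u\le CI$ and
\[
\|D^2u(x)-D^2u(x')\|\le C\big(|x-x'|^{1/30}+n^{-\alpha/1920}\big)\quad\forall\,x,x'\in\bom .
\]
\end{lemma}

This estimate comes from the curvature of the boundaries. We compare the tangential Hessians at two points by a maximum principle, and cancel the boundary terms with multiples of $h$ and $h^*(Du)$. The linearised operator turns these corrections into a term of order $n$, which forces the two Hessians to be close (Lemma \ref{tan}). H\"older densities cannot be differentiated, and we treat them by maximum principles for two and three collinear points (Lemmas \ref{normal} and \ref{three}).

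Several ingredients are borrowed. The scheme of \S\ref{s3} is that of Urbas \cite{U}. The doubling of variables follows Ishii and Lions \cite{IL}, and the three-point function is Korevaar's concavity function \cite{K}. The distance $\psi$ in \S\ref{s5} comes from the pseudo-Euclidean geometry of \cite{KMW}, and its sign on a convex boundary is used in \cite{CT}. The reflected comparison function in \S\ref{s7} is taken from \cite[\S6]{CLW}.

The paper is arranged as follows. After the preliminaries in \S\ref{s2}, we prove the uniform obliqueness and bound $D^2u$ for smooth densities in \S\ref{s3}. In \S\ref{s4} we determine the normal second derivative, and in \S\ref{s5} we estimate the oscillation of $D^2u$ for smooth densities. Lemma \ref{key} is proved in \S\ref{s6}, Theorem \ref{main} in \S\ref{s7}, and Theorem \ref{examples} in \S\ref{s8}.

\section{Preliminaries}\label{s2}

In \S\S\ref{s2}--\ref{s7}, the positive constants $c,C$ and those implicit in $O(\cdot)$ and $\approx$ depend only on $\kappa,\alpha$, and $n$ is large depending on $\kappa,\alpha$. We write
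\[
y=Du(x),\qquad A=D^2u(x),\qquad A(\xi,\zeta)=A\xi\cdot\zeta,
\]
and regard functions of $y$, such as $h^*$ and $Dh^*$, as functions of $x$. A prime indicates evaluation at a second point $x'$. The Legendre transform $v$ of $u$ solves the same problem with $(x,h,V,A)$ and $(y,h^*,W,A^{-1})$ interchanged. We call this \emph{duality}.

We can extend $V,W$ to $\R^n$ and mollify $V,W,h,h^*$ without changing $\kappa$. By the stability of optimal maps, it suffices to prove the estimates for smooth data. In that case $u\in C^\infty(\bom)$ and $A>0$ on $\bom$, by \cite{U} and the Schauder theory. We often work under the bound
\begin{equation}\label{B}
\Lambda^{-1}I\le A\le\Lambda I\quad\text{on }\bom .
\end{equation}
Along a smooth path of data, the least $\Lambda$ in \eqref{B} varies continuously. This follows from uniqueness and the implicit function theorem, since the linearised problem is oblique with one-dimensional kernel and cokernel.

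By \eqref{dom}, $B_c\subset\Om\subset B_C$ and $|h|\approx\dist(\cdot,\pom)$ in $\Om$. Moreover $|Dh|\le C$ in $\Om$, and $|Dh|\ge c$ where $h\ge-3/4$. Given $x_0\in\pom$, we put $y_0=Du(x_0)$ and
\[
p=Dh(x_0),\quad q=Dh^*(y_0),\quad \ell=p\cdot(x_0-x),\quad \ell^*=q\cdot(y_0-y).
\]
Then in $\bom$,
\begin{equation}\label{ell}
\ell\ge|h|+c|x-x_0|^2,\qquad \ell^*\ge|h^*|+c|y-y_0|^2 .
\end{equation}
Since $\log\det A=W-V=\log(|\Om^*|/|\Om|)+O(1)=O(n)$, we also have $\tr A\ge cn$ and $\tr A^{-1}\ge cn$.

Let $\omega=Dh\cdot Dh^*$. As $h$ and $h^*(Du)$ both define $\Om$, there is a function $\chi>0$ on $\pom$ with
\[
A\,Dh^*=\chi Dh,\qquad \chi\omega=A(Dh^*,Dh^*)>0 .
\]
On $\pom$ we denote by $\p_*$ the derivative along the outward vector $Dh^*$. Thus $\p_*y=\chi Dh$, $\p_*h=\omega$ and $\p_*h^*=\chi\omega$. Where $\omega>0$, let
\[
\Pi e=e-\omega^{-1}(Dh\cdot e)Dh^*
\]
be the projection onto $(Dh)^\perp$ along $Dh^*$. On $\pom$ we have
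\begin{align}
A(e,e)&=A(\Pi e,\Pi e)+\chi\omega^{-1}(Dh\cdot e)^2,\label{split}\\
(\p_*A)(\tau,\tau)&=\chi D^2h(\tau,\tau)-D^2h^*(A\tau,A\tau)\quad\text{for }\tau\perp Dh.\label{flux}
\end{align}
The second identity is obtained by differentiating $h^*(Du)=0$ twice along $\pom$.

\begin{lemma}\label{schur}
Let $N_0,N_1$ be positive definite, let $p_0,p_1\ge0$ with $p_0+p_1=1$, and suppose that $N:=p_0N_0+p_1N_1\le\bar N$. Then for any $e\ne0$,
\[
\log\det\bar N-\sum p_i\log\det N_i\ge\log\frac{\bar N(e,e)}{N(e,e)} .
\]
\end{lemma}

\begin{proof}
Let $|e|=1$. For $M>0$ we have $\det M=M(e,e)\det M^e$, where $M^e$ is the form $\xi\mapsto\min_tM(\xi+te,\xi+te)$ on $e^\perp$. The map $M\mapsto\log\det M^e$ is increasing and concave. Also $\sum p_i\log N_i(e,e)\le\log N(e,e)$.
\end{proof}

\section{Uniform obliqueness and second derivative estimate}\label{s3}

In this section and in \S\ref{s5} we assume, in addition to \eqref{den}, that
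\begin{equation}\label{S}
|DV|,\ |DW|,\ \|D^2V\|,\ \|D^2W\|\le n^{1/4}.
\end{equation}
Let $\cL=u^{ij}\p_{ij}-DW\cdot D$, where $(u^{ij})=A^{-1}$. Differentiating \eqref{MA}, we obtain
\begin{equation}\label{L}
\cL x=-DW,\qquad \cL y=-DV,\qquad \cL A=\cQ+A\,D^2W A-D^2V,
\end{equation}
where $\cQ(e,e)=\tr(A^{-1}\p_eA\,A^{-1}\p_eA)\ge0$. The operator $\cL$ is invariant under duality, and
\begin{equation}\label{Lh}
\cL h=\tr(A^{-1}D^2h)+O(n^{1/4}),\qquad \cL h^*=\tr(AD^2h^*)+O(n^{1/4}).
\end{equation}
In particular $\cL h\ge cn$. Applying the maximum principle to $\varphi+h$ gives the following.
\begin{itemize}
\item[(M)] If $\cL\varphi\ge-n^{3/4}$ in $\Om$ and $\varphi\le0$ on $\pom$, then $\varphi\le|h|$ in $\Om$. Hence $\p_*\varphi\ge-\omega$ at any boundary point where $\varphi=0$.
\end{itemize}

\begin{lemma}\label{C11}
Under \eqref{S}, the bound \eqref{B} holds with a constant $\Lambda_0=\Lambda_0(\kappa,\alpha)$.
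\end{lemma}

\begin{proof}
Join $h,h^*$ linearly to $\frac12|x|^2-1$ and $V,W$ linearly to $0$, normalising the masses. All hypotheses are preserved, and at the end of the path $A=I$. So it suffices to show that, for one large fixed $\Lambda$, the least constant in \eqref{B} cannot equal $\Lambda$ when $n$ is large. Suppose that it does. By duality we may assume $\max\|A\|=\Lambda$. In this proof $c,C$ are independent of $\Lambda$, and $n$ is large depending on $\Lambda$.

\emph{Step 1: obliqueness.} Let $\omega|_\pom$ attain its minimum at $x_0$. By Taylor's formula and \eqref{ell}, on $\pom$ we have
\[
0\le\omega-\omega(x_0)\le D^2h(x_0)(q,x-x_0)+D^2h^*(y_0)(p,y-y_0)+C(\ell+\ell^*).
\]
The right hand side is affine in $(x,y)$, so (M) applies to its negative. At $x_0$ we obtain
\[
D^2h(q,q)+\chi D^2h^*(p,p)\le C(1+\chi)\omega .
\]
Hence $\omega\ge c$ on $\pom$.

\emph{Step 2: the normal direction.} The eigenvalues $\lambda_i$ of $A$ satisfy
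\[
\lambda_i^{-1}\le3+\frac{\Lambda}{\log\Lambda}\log_+\lambda_i^{-1},\qquad
\sum\log_+\lambda_i^{-1}\le\sum\log_+\lambda_i+Cn\le C\tr A .
\]
Thus $\tr A^{-1}\le C(\Lambda/\log\Lambda)\tr A$. By the dual inequality and \eqref{Lh}, we have $\cL h^*\le\bar\chi\cL h$ with $\bar\chi=C\Lambda/\log\Lambda$. The maximum principle gives $h^*\ge\bar\chi h$, and so $\chi\le\bar\chi$.

\emph{Step 3: the tangential directions.} Let $M$ be the maximum of $A(\tau,\tau)$ over the unit tangent vectors of $\pom$, attained at $(x_0,\tau)$. Suppose $M\ge\bar\chi$. We apply \eqref{split} to the fixed vector $\tau$ and use
\[
Dh\cdot\tau=D^2h(x_0)(\tau,x-x_0)+O(|x-x_0|^2).
\]
By Step 1 and \eqref{ell}, there is a vector $b$ with $|b|\le C$ such that
\[
A(\tau,\tau)\le M\big(1+b\cdot(x-x_0)+C\ell+C\ell^*\big)\quad\text{on }\pom,
\]
with equality at $x_0$. By (M) and \eqref{flux},
\[
-CM(1+\bar\chi)\le(\p_*A)(\tau,\tau)\le\kappa\bar\chi-\kappa^{-1}M^2 .
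\]
Therefore $M\le C\bar\chi$ in any case, and $\|A\|\le C\bar\chi$ on $\pom$ by \eqref{split}. Applying (M) to $A(e,e)-C\bar\chi$, we get $\Lambda\le C\Lambda/\log\Lambda$. This is false for large $\Lambda$.
\end{proof}

From now on $\Lambda=2\Lambda_0$ in \eqref{B}. Under \eqref{B} we have $\chi\approx1$ on $\pom$, and $\omega\approx1$ in a collar $\mathcal N=\{x\in\bom:|h|\le c\}$.

\section{The normal second derivative}\label{s4}

We show that in high dimensions $\chi$ is determined by the ratio of traces
\[
\cT=\frac{\tr(AD^2h^*)}{\tr(A^{-1}D^2h)} .
\]
Condition \eqref{S} is not assumed in this section.

\begin{lemma}\label{normal}
Assume \eqref{B}. Let $x_*\in\pom$, and suppose that $|\cT-T_0|\le\eta$ in $\Om\cap B_{n^{-1/6}}(x_*)$ for some constants $T_0\approx1$ and $\eta\le C$. Then
\[
\big|h^*/h-T_0\big|\le C(\eta+n^{-\alpha/6})\quad\text{in }\Om\cap B_{n^{-1/2}}(x_*).
\]
In particular the same bound holds for $|\chi(x_*)-T_0|$.
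\end{lemma}

\begin{proof}
We prove the lower bound for $h^*/h$. The proof allows both radii to change by constant factors, so the upper bound follows by duality.

Put $\rho=n^{-1/6}$ and $\eps=n^{-\alpha/6}$. Fix $\bar x\in\Om\cap B_{n^{-1/2}}(x_*)$, and let $x_0\in\pom$ be a nearest point. With large constants $C_1,C_2,C_3$ and an arbitrary $\eps'>0$, define
\[
k=\frac{T_0-\eta-C_2\eps}{|q|},\qquad \delta=-kh-C_1\rho^{-2}\ell^2-\eps',\qquad \Phi(s)=s+C_3s_+^{1+\alpha/2}.
\]
We may assume $k>0$. Then $\delta$ is concave and negative on $\pom$. By \eqref{ell}, on the set $\{\delta\ge0\}$ we have $\delta\le C\rho^2$ and $|x-x_0|\le C\rho/\sqrt{C_1}$. We fix $C_1$ so that the hypothesis on $\cT$ holds on this set.

Let $H$ be the support function of $\Om^*$. For $x,x'\in\bom$ write $x-x'=te$ with $|e|=1$, and put $J=\frac t2(\delta(x)+\delta(x'))$. We claim that
\begin{equation}\label{F}
F(x,x'):=H(x-x')-u(x)+u(x')-\Phi(J)\ge0\quad\text{if }t\le1/n .
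\end{equation}
Letting $t\to0$ and $\eps'\to0$ in \eqref{F}, and minimising over $e$, we obtain
\[
\dist(Du(\bar x),\p\Om^*)\ge k|h(\bar x)|-C_1\rho^{-2}\ell(\bar x)^2\ge(k-C\rho)|h(\bar x)|,
\]
which gives the lemma.

Suppose that $F$ has a negative minimum at $(x,x')$. Since $u(x)-u(x')\le H(x-x')$, we have $t>0$ and $J>0$. Also $1\le\Phi'(J)\le1+\eps$.

\emph{Step 1: first variation.} By concavity, the derivative of $J$ as $x$ moves in the direction $e$ is at most $\delta(x)$. Shortening the segment at $x$ therefore gives
\[
0\le H(e)-e\cdot y\le\Phi'\delta(x)\le C\rho^2 .
\]
In the same way $\delta(x')\ge0$. Hence $x,x'\in\Om$. By uniform convexity, $y$ is within $C\rho$ of the point $y_e\in\p\Om^*$ with outer normal $e$. The Lagrange multiplier $\lambda$ of the constraint $t\le1/n$ satisfies $0\le\lambda\le C\rho^2$.

\emph{Step 2: variations preserving the length.} The Hessian of $F+\lambda t$ is nonnegative on pairs $(\xi,\xi')$ with $\xi-\xi'\perp e$. Let $\pi$ be the orthogonal projection onto $e^\perp$, and let $S=\pi D^2h^*(y_e)\pi/|Dh^*(y_e)|$. On $e^\perp$, the matrix $D^2H(te)$ is the inverse of $tS$. On the above pairs we also have
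\[
D^2J\ge\tfrac t2\big(D^2\delta(x)(\xi,\xi)+D^2\delta(x')(\xi',\xi')\big).
\]
Take $\xi'=M\xi$ with $M=I-tSA\pi$, so that $Me=e$. Since $\Phi''\ge0$, we obtain $M^TA'M\ge A-tR$, where
\[
R=\pi ASA\pi+kD^2h(x)+C\rho^{-2}p\otimes p+C\eps I\ge0 .
\]
Now $\log\det M=-t\tr(SA)+O(nt^2)$ and $\tr(A^{-1}\pi ASA\pi)=\tr(SA)+O(1)$. Moreover $\tr(SA)=|q|^{-1}\tr(AD^2h^*)+O(\rho n)$. It follows that
\begin{align*}
&\log\det(A-tR)-2\log\det M-\log\det A\\
&\qquad\ge t\big(\tr(SA)-k\tr(A^{-1}D^2h)-C\eps n\big)\ge\eps nt,
\end{align*}
if $C_2$ is large. By Lemma \ref{schur},
\begin{equation}\label{gain}
\log\det A'-\log\det A\ge\eps nt+\log_+\frac{A'(e,e)}{A(e,e)} .
\end{equation}
The left hand side is at most $Ct^\alpha$, by \eqref{den} and \eqref{B}. This excludes $t=1/n$.

\emph{Step 3: variations along the segment.} Since $t<1/n$, each endpoint can move freely along $e$. With $j=-D\delta(x)\cdot e$, the two second variations give
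\[
A(e,e)\le\Phi'j+C\rho^{-2}t,\qquad A'(e,e)\ge\Phi'j+\Phi''J_1^2-C\rho^{-2}t,
\]
where $J_1=J/t-\frac t2D\delta(x')\cdot e$. The first inequality implies $j\ge c$. Hence $\delta(x')\ge ct$ and $J_1\ge J/t\ge ct$. Consequently
\[
\Phi''J_1^2\ge cC_3J^{1+\alpha/2}t^{-2}\ge cC_3t^\alpha .
\]
As $\rho^{-2}=o(\eps n)$, the right hand side of \eqref{gain} is at least $cC_3t^\alpha$. For large $C_3$ this is a contradiction.
\end{proof}

\section{Oscillation of the second derivatives}\label{s5}

In this section we assume \eqref{S}, so that \eqref{B} holds, and prove the following.

\begin{lemma}\label{osc}
For all $x,x'\in\bom$, we have $\|A-A'\|\le C(|x-x'|+n^{-\alpha/2})^{1/30}$.
\end{lemma}

\subsection{A two-point operator}
Given $x,x'$, choose a basis $v_i$ with $A'(v_i,v_j)=\delta_{ij}$ and $A(v_i,v_j)=s_i^2\delta_{ij}$. Then $s_i\approx1$, and by \eqref{den},
\begin{equation}\label{si}
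\sum\log s_i=O(1).
\end{equation}
Let $D_i$ be the derivative in $x$ along $v_i/s_i$, and $D_i'$ the derivative in $x'$ along $v_i$. The operator
\[
\cM=\cL+\cL'+2\sum D_iD_i'
\]
has principal part $\sum(D_i+D_i')^2$. Hence $\cM\Phi\le0$ at an interior maximum of a function $\Phi(x,x')$. The function
\[
\psi=(x-x')\cdot(y-y')\approx|x-x'|^2
\]
satisfies
\begin{equation}\label{psi}
\cM\psi=\sum(4-2s_i-2s_i^{-1})+O(n^{1/4}|x-x'|)\le Cn^{1/4}|x-x'| .
\end{equation}
By the convexity of the domains, $\p_*\psi\ge0$ in each variable.

We shall also maximise over vectors $\xi,\zeta$ normalised by
\begin{equation}\label{unit}
A^{-1}(\xi,\xi)=1,\qquad A'(\zeta,\zeta)=1 .
\end{equation}
Given such $\xi$ at $x$, put $\tau=A^{-1}\xi$. We extend $\xi$ to points $z$ near $x$ by normalising the vector $\frac12(\xi+A(z)\tau)$. Its squared length for $A^{-1}(z)$ is $\frac14(A^{-1}(z)(\xi,\xi)+2+A(z)(\tau,\tau))$, whose gradient vanishes at $x$. Put $Q=\frac14\cQ(\tau,\tau)$. By \eqref{L}, its dual, and the symmetry of $D^3u$, at $x$ we have
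\begin{equation}\label{field}
D\xi=\tfrac12(DA)\tau,\qquad \sum A^{-1}(D_i\xi,D_i\xi)=Q,\qquad \tau\cdot\cL\xi=Q+O(n^{1/4}).
\end{equation}
Dually, $\zeta$ extends to a normalised field near $x'$ such that, for some $Q'\ge0$,
\begin{equation}\label{field'}
\sum A'(D_i'\zeta,D_i'\zeta)=Q',\qquad A'\zeta\cdot\cL'\zeta=Q'+O(n^{1/4}).
\end{equation}

\subsection{Mixed and tangential derivatives}

\begin{lemma}\label{mixed}
At each point of $\mathcal N$ there is $t\approx1$ with $|Dh-tA\,Dh^*|\le C|h|^{1/2}$.
\end{lemma}

\begin{proof}
Let $x_0\in\pom$ be nearest to the given point, and consider
\[
\varphi=A(q,q)A^{-1}(p,p)=(p\cdot q)^2+A(q,q)\min_tA^{-1}(p-tAq,p-tAq).
\]
The minimum is attained at $t=p\cdot q/A(q,q)\approx1$. On $\pom$ we have $A\,Dh^*=\chi Dh$, and so $\varphi\le(p\cdot q)^2+C|x-x_0|^2$. By \eqref{L} and the Cauchy--Schwarz inequality, $\cL\log A(q,q)\ge-Cn^{1/4}$. The same holds for $\log A^{-1}(p,p)$. Hence (M) gives
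\[
\log\varphi\le\log(p\cdot q)^2+C\ell+|h|\quad\text{in }\Om .
\]
At the given point $\ell$ and $|x-x_0|$ are $O(|h|)$, and the lemma follows.
\end{proof}

For $x,x'\in\mathcal N$ write $\hat\xi=\Pi^T\xi$ and $\hat\zeta=\Pi'\zeta$. Let $\lambda(x,x')$ be the maximum of $\hat\xi\cdot\hat\zeta$ under \eqref{unit}. It is the least number such that
\begin{equation}\label{lam}
A(\Pi\Pi'e,\Pi\Pi'e)\le\lambda^2A'(e,e)\quad\forall\,e\in\R^n .
\end{equation}
Since $\Pi\Pi'$ is the identity on a subspace of codimension at most two, we have $s_i\le\lambda$ for all but at most two indices.

\begin{lemma}\label{tan}
Let $n^{-1/9}\le r\le c$. If $x,x'$ lie within distance $r^5$ of the same boundary point, then $\lambda(x,x')\le1+Cr$.
\end{lemma}

\begin{proof}
For $x,x'\in\mathcal N$ and $\xi,\zeta$ as in \eqref{unit}, put
\[
U_0=\hat\xi\cdot\hat\zeta+\tfrac r2\big(|\hat\xi|^2+|\hat\zeta|^2\big),\qquad
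\Psi=r^{-2}\psi+r^{-8}\big(h(x)^2+h(x')^2\big).
\]
It suffices to prove $\max(U_0-\Psi)\le1+Cr$, and we may assume that this maximum is at least $1$. In this proof the subscript $0$ on $x,y,\hat\xi,\hat\zeta$ marks their values at a maximum point. Thus we have to show that $\lambda_0:=\hat\xi_0\cdot\hat\zeta_0\le1+Cr$. Note that $\lambda_0\ge1-Cr$.

\emph{Step 1: the corrected function.} The constants
\[
k_1=\frac{D^2h(x_0)(\hat\zeta_0,\hat\zeta_0)}{2\omega(x_0)},\qquad
k_2=\frac{D^2h^*(y_0)(\hat\xi_0,\hat\xi_0)}{2\omega(x_0)}
\]
satisfy $k_1,k_2\approx1$. Define
\begin{align*}
B&=k_1\big(\lambda_0h^*(y')-\lambda_0^{-1}h^*(y)\big)+k_2\big(\lambda_0h(x)-\lambda_0^{-1}h(x')\big),\\
U&=U_0-r^2\big(|\hat\xi-\hat\xi_0|^2+|\hat\zeta-\hat\zeta_0|^2\big),\\
\Phi&=U-\Psi+B-r^2|x-x_0|^2-C_1r\big(h(x)+h(x')\big),
\end{align*}
where $C_1$ is chosen in Step 2, and $r$ is so small that $C_1r\le1$. We work at a maximum point of $\Phi$. There $|x-x'|\le Cr$ and $|h(x)|+|h(x')|\le Cr^4$, as at the maximum point of $U_0-\Psi$. Comparing the two maxima, we find
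\[
|x-x_0|+|\hat\xi-\hat\xi_0|+|\hat\zeta-\hat\zeta_0|\le Cr .
\]

Let $\tilde\zeta=\p U/\p\hat\xi=\hat\zeta+r\hat\xi+O(r^3)$ and $\tilde\xi=\p U/\p\hat\zeta=\hat\xi+r\hat\zeta+O(r^3)$. Maximality in $\xi$ and $\zeta$ gives
\begin{equation}\label{mult}
\Pi\tilde\zeta=\mu\tau,\qquad \Pi'^T\tilde\xi=\mu'A'\zeta,
\end{equation}
with $\mu=\hat\xi\cdot\tilde\zeta$ and $\mu'=\tilde\xi\cdot\hat\zeta$. Let $\lambda=\lambda(x,x')$. Comparing with the vectors that attain $\lambda$, we get
\[
\tfrac12(\mu+\mu')=U+O(r^3)\ge\lambda+r\lambda-Cr^2 .
\]
Hence $\lambda,\mu,\mu'$ all equal $\lambda_0+O(r)$, and
\begin{equation}\label{gap}
\sqrt{\mu\mu'}\ge\lambda+r/4 .
\end{equation}
By \eqref{mult} we have $\tau\perp Dh$. Lemma \ref{mixed} and $\hat\zeta\perp Dh(x')$ then give
\begin{equation}\label{small}
\xi\cdot Dh^*=O(r),\quad \tilde\zeta\cdot Dh=O(r),\quad \xi=\hat\xi_0+O(r),\quad \tau=\lambda_0^{-1}\hat\zeta_0+O(r).
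\end{equation}
The dual relations hold at $x'$. We now extend $\xi,\zeta$ as in \eqref{field}, \eqref{field'}, so that $\Phi$ is a function of $(x,x')$ with a local maximum. We use repeatedly the formula
\begin{equation}\label{prod}
\Pi^T\xi\cdot\tilde\zeta=\xi\cdot\tilde\zeta-\omega^{-1}(\xi\cdot Dh^*)(\tilde\zeta\cdot Dh),
\end{equation}
in which each of the last two factors is $O(r)$.

\emph{Step 2: both points are interior.} Suppose $x\in\pom$. By \eqref{prod}, the term of $\p_*U$ containing $\p_*\Pi$ is $O(r)$. Using \eqref{mult}, \eqref{field}, \eqref{flux} and \eqref{small}, we obtain
\[
\p_*U=\tfrac\mu2(\p_*A)(\tau,\tau)+O(r)=\omega\big(\chi k_1\lambda_0^{-1}-k_2\lambda_0\big)+O(r)=-\p_*B+O(r).
\]
Since $\p_*\Psi\ge0$, it follows that $\p_*\Phi\le Cr-C_1r\omega<0$ if $C_1$ is large. This is impossible at a maximum. The function $B$ is invariant under duality combined with the exchange of the two points. So the same argument shows that $x'\notin\pom$. Therefore $\cM\Phi\le0$.

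\emph{Step 3: the third derivative terms.} The functions $\omega$, $e\cdot Dh$ and $e\cdot Dh^*$, for a fixed unit vector $e$, have bounded gradients, and their images under $\cL$ are $O(n)$. As $r^2n\ge1$, we deduce from \eqref{field} and \eqref{mult}--\eqref{prod} that
\[
\tilde\zeta\cdot\cL\hat\xi=\mu Q+O\big(rn+r\sqrt{nQ}\big),\qquad
\sum|D_i\hat\xi-\Pi^TD_i\xi|^2\le Cr^2n .
\]
The dual estimates hold for $\hat\zeta$. Since $U$ is convex in each of $\hat\xi,\hat\zeta$,
\begin{align*}
\cM U&\ge\tilde\zeta\cdot\cL\hat\xi+\tilde\xi\cdot\cL'\hat\zeta+2\sum D_i\hat\xi\cdot D_i'\hat\zeta\\
&\ge\mu Q+\mu'Q'-2\lambda\sqrt{QQ'}-Cr\sqrt{n(Q+Q')}-Crn .
\end{align*}
By \eqref{gap}, the first three terms add up to at least $cr(Q+Q')$. Hence $\cM U\ge-Crn$. Moreover $\cL(h^2)\le C$, because $h\cL h\le0$. With \eqref{psi} this gives $\cM\Psi\le Cn^{1/4}r^{-1}+Cr^{-8}\le Crn$. We conclude that
\begin{equation}\label{MB}
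\cM B\le Crn .
\end{equation}

\emph{Step 4: the curvature term.} By \eqref{Lh} and \eqref{dom},
\[
\lambda\,\cM B=k_1\tr\big(D^2h^*(\lambda^2A'-A)\big)+k_2\tr\big(D^2h(\lambda^2A^{-1}-A'^{-1})\big)+O(rn).
\]
In the basis $v_i$, the right hand side has the form $\sum c_i(\lambda^2-s_i^2)+O(rn)$. Here $c_i\approx1$, by the uniform convexity. At most two of these terms are negative. Hence by \eqref{si},
\[
\lambda\,\cM B\ge c\sum\log(\lambda/s_i)-Crn\ge cn\log\lambda-Crn .
\]
Together with \eqref{MB} this yields $\lambda\le1+Cr$, and so $\lambda_0\le1+Cr$.
\end{proof}

\subsection{Proof of Lemma \ref{osc}}
Let $x_0\in\pom$ and $n^{-\alpha/6}\le\rho\le c$. For $x,x'\in\bom\cap B_\rho(x_0)$, apply Lemma \ref{tan} with $r=\rho^{1/5}$ to both $(x,x')$ and $(x',x)$. Then $s_i=1+O(\rho^{1/5})$ for all but at most four indices. So the oscillation of $\cT$ in $B_\rho(x_0)$ is $O(\rho^{1/5})$. By Lemma \ref{normal}, the same is true of $\chi$. Now \eqref{split} and \eqref{lam} show that
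\[
\|A(x)-A(x_0)\|\le C\rho^{1/5}\quad\text{for }x\in\pom\cap B_\rho(x_0).
\]
By \eqref{ell}, it follows that $A\le A(x_0)+C(\rho^{1/5}+\rho^{-2}\ell)I$ on all of $\pom$. By (M) this inequality extends to $\Om$ with a larger $C$. The same holds for $A^{-1}$. Taking $|x-x_0|\le\rho^3$, we obtain
\begin{equation}\label{bdosc}
\|A(x)-A(x_0)\|\le C\big(|x-x_0|+n^{-\alpha/2}\big)^{1/15}\quad\forall\,x\in\bom,\ x_0\in\pom .
\end{equation}

Next let $n^{-\alpha/4}\le r\le c$. Maximise
\[
\Phi=\xi\cdot\zeta-r^{-2}\psi+rh(x)
\]
over $x,x'\in\bom$ and $\xi,\zeta$ as in \eqref{unit}. At the maximum $|x-x'|\le Cr$. Also $\zeta=\mu\tau$ and $\xi=\mu A'\zeta$, where $\mu=\xi\cdot\zeta=\max s_i$. If both points were interior, then \eqref{psi}, \eqref{field} and \eqref{field'} would give
\[
\cM\Phi\ge\mu\big(Q+Q'-2\sqrt{QQ'}\big)-Cn^{1/4}r^{-1}+crn>0 .
\]
So one of the points is on $\pom$, and $\max\Phi\le1+Cr^{1/15}$ by \eqref{bdosc}. Consequently $A\le(1+Cr^{1/15})A'$ whenever $|x-x'|\le r^2$. This proves Lemma \ref{osc}. \qed

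\section{H\"older continuous densities}\label{s6}

We now drop \eqref{S} and prove Lemma \ref{key}. In this section
\[
\sigma=n^{-\alpha/8},\qquad \rho=\sigma^{1/8},\qquad \theta=\rho^{1/30}=n^{-\alpha/1920},\qquad t_0=\rho^3n^{-1/2}.
\]
Extend $V,W$ to $\R^n$ with the same oscillation and seminorm. Apply the Lasry--Lions inf-sup convolution \cite{LL} with parameter $Cn^{-1/4}$, mollify slightly, and normalise the masses. We obtain smooth functions $\tilde V,\tilde W$ satisfying \eqref{den}, \eqref{S} and
\[
|V-\tilde V|\le C\sigma,\qquad |W-\tilde W|\le C\sigma .
\]
A tilde marks the quantities belonging to the corresponding solution $\tilde u$. By Lemma \ref{osc}, the oscillation of $\tilde A$ on balls of radius $C\rho$ is $O(\theta)$. We shall prove that \eqref{B} implies
\begin{equation}\label{close}
\|A-\tilde A\|\le C\theta\quad\text{on }\bom .
\end{equation}
By Lemma \ref{C11}, \eqref{close} improves the constant $2\Lambda_0$ in \eqref{B} to $\frac32\Lambda_0$. By continuity along the linear path from $(\tilde V,\tilde W)$ to $(V,W)$, both \eqref{B} and \eqref{close} then hold unconditionally. Lemma \ref{key} follows from \eqref{close} and Lemma \ref{osc}. So we assume \eqref{B} for the rest of the section.

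\begin{lemma}\label{grad}
We have $|Du-D\tilde u|\le C\sqrt{\sigma/n}=C\rho t_0$.
\end{lemma}

\begin{proof}
Let $\tilde y=D\tilde u(x)$ and $\bar x=Dv(\tilde y)$. Consider
\[
\varphi=u(x)+v(\tilde y)-x\cdot\tilde y\approx|y-\tilde y|^2\approx|x-\bar x|^2 .
\]
By \eqref{L},
\[
\tilde\cL\varphi=\tr(\tilde A^{-1}A)+\tr\big(\tilde AA(\bar x)^{-1}\big)-2n-D\tilde W(\tilde y)\cdot(y-\tilde y)-D\tilde V(x)\cdot(\bar x-x).
\]
Since $s-1\ge\log s$, the first three terms add up to at least
\[
\log\det A(x)-\log\det A(\bar x)=W(y)-W(\tilde y)+V(\bar x)-V(x).
\]
Hence $\tilde\cL\varphi\ge-C\sigma-Cn^{1/4}\varphi$. On $\pom$, uniform convexity gives
\[
\tilde\p_*\varphi=Dh^*(\tilde y)\cdot(y-\tilde y)+\tilde\chi Dh(x)\cdot(\bar x-x)\le-c\varphi .
\]
So for a small constant $c_1$, a positive maximum of $e^{c_1h}\varphi$ is interior. At that point $0\ge-C\sigma+cn\varphi$.
\end{proof}

\begin{lemma}\label{three}
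Let $0\le\eta\le C$. Suppose that
\begin{equation}\label{hyp}
|h^*(Du(x))|\le(\tilde\chi(z)+\eta)|h(x)|\quad\text{for }z\in\pom,\ x\in\Om\cap B_{n^{-1/2}}(z).
\end{equation}
Then at every point of $\bom$ and for every $e$,
\[
A(e,e)^{1/2}\le(1+C\theta)\tilde A(e,e)^{1/2}+C(\eta+\theta)|Dh\cdot e| .
\]
\end{lemma}

\begin{proof}
Fix $x_*\in\bom$. Put $G=\tilde A(x_*)$ and $|e|_G=G(e,e)^{1/2}$. Let $m=C_1(\eta+\theta)$, with $C_1$ large, if $h(x_*)\ge-1/2$. Otherwise let $m=0$. For $x_0\ne x_1$ in $\bom$ and $s\in(0,1)$, set $p_0=1-s$, $p_1=s$ and
\begin{gather*}
x=p_0x_0+p_1x_1,\qquad J=p_0u(x_0)+p_1u(x_1)-u(x),\\
r=|x_1-x_0|_G+m|h(x_1)-h(x_0)|,\qquad a=p_1r,\qquad b=p_0r,\\
\gamma=1-\theta t_0^{-\alpha}(a^\alpha+b^\alpha),\qquad w=\rho^{-2}|x-x_*|^2+\theta e^{h(x)/\rho^2}.
\end{gather*}
Let
\[
R=\sup_{r\le t_0}\frac{2J}{ab\,\gamma\,e^{w}} .
\]
We claim that $R\le1+C_0\theta$ for a large constant $C_0$. The lemma follows by letting the segment shrink to $x_*$. Suppose that the claim is false.

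\emph{Step 1: the supremum is attained.} The quotient $2J/(p_0p_1|x_1-x_0|^2)$ is an average of $A(e,e)$ over the segment, where $e$ is its direction. Since $u$ is smooth, $2Je^{-w}/(ab)$ extends to a Lipschitz function of $(x_0,x_1,e,s)$, where $x_0=x_1$ and $s\in\{0,1\}$ are now allowed. No such degenerate configuration is maximal. Indeed, it can be moved by $O(t)$ so that a vanishing $a$ or $b$ becomes $t$, and this decreases $\gamma$ by a multiple of $t^\alpha$. So $R$ is attained with $a,b>0$.

At the maximum $w\le C$. Thus $|x-x_*|\le C\rho$, and $\tilde A=G+O(\theta)$ on the segment. If $r=t_0$, comparing $u$ with $\tilde u$ by Lemma \ref{grad} gives $R\le1+C\theta$. Hence $r<t_0$. We write $y_i=Du(x_i)$, $A_i=D^2u(x_i)$ and $E=(x_1-x_0)/r$.

\emph{Step 2: the endpoints are interior.} Suppose, after relabelling, that $x_1\in\pom$. Then $m>0$. The function $J-\frac R2ab\gamma e^w$ is maximal, and $r\p_r\log(ab\gamma)=2+O(\theta)$. Its first variations in $x_1$ and $x_0$ give
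\begin{equation}\label{first}
\begin{split}
y_1-y&=Kb\big(GE+\varsigma mDh(x_1)\big)+JDw+\lambda_1Dh(x_1),\\
y-y_0&=Ka\big(GE+\varsigma mDh(x_0)\big)-JDw-\lambda_0Dh(x_0).
\end{split}
\end{equation}
Here $K=(1+O(\theta))Re^w\in[1,C]$. The multipliers $\lambda_i$ are nonnegative and vanish if $x_i\in\Om$. Finally $|\varsigma|\le1$, and $\varsigma=1$ if $h(x_1)>h(x_0)$.

First let $x_0\in\Om$. Put $j=Dh(x_1)\cdot E\ge0$. We have $G\,Dh^*(y_1)=\tilde\chi(x_1)Dh(x_1)+O(\theta)$. So for large $C_1$, the sum of the equations \eqref{first} gives
\[
(y_1-y_0)\cdot Dh^*(y_1)\ge r\big(\tilde\chi(x_1)j+cm\big).
\]
On the other hand, by \eqref{hyp},
\[
(y_1-y_0)\cdot Dh^*(y_1)\le|h^*(y_0)|+Cr^2\le r(\tilde\chi(x_1)+\eta)j+Cr^2 .
\]
These two inequalities are incompatible for large $C_1$.

Now let $x_0\in\pom$. Then $|h(x)|\le Cab$. Hence $|h^*(y)|\le Cab$ and
\[
Dh^*(y)\cdot Dw\ge c\theta\rho^{-2}-C\rho^{-1}\ge\rho^{-1}.
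\]
Let $\bar y=p_0y_0+p_1y_1\in\overline{\Om^*}$. Since $p_1b=p_0a$, \eqref{first} gives
\[
\bar y-y=JDw+O(ab)+\sum p_i\lambda_iDh(x_i).
\]
We have $J\approx ab$, and $Dh^*(y)\cdot Dh(x_i)>0$ by the obliqueness. Therefore
\[
h^*(y)\le h^*(\bar y)+Dh^*(y)\cdot(y-\bar y)\le-c\rho^{-1}ab,
\]
which is again a contradiction.

\emph{Step 3: translating the segment.} Assume from now on that $a\le b$. We extend $E$ to a function of $(x,a,b)$ near the maximum point such that
\begin{equation}\label{cons}
|E|_G+m|\Gamma|=1,\qquad \Gamma:=\frac{h(x+bE)-h(x-aE)}{a+b} .
\end{equation}
As $\Gamma$ is the average of $E\cdot Dh$ over the segment, its derivatives in $(x,a,b,E)$ up to second order are bounded, by \eqref{dom}. If $m=0$ or $\Gamma\ne0$, we solve \eqref{cons} by rescaling $E$. Otherwise $|Dh(x)|\ge c$ and $E\cdot Dh(x)=O(r)$, and we solve $|E|_G=1$, $\Gamma=0$ in the plane spanned by $E$ and $Dh(x)$. In both cases the implicit function theorem bounds the first and second derivatives of $E$ at the maximum point by $C$. The function
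\[
\Xi=b\,u(x-aE)+a\,u(x+bE)-(a+b)u(x)-\tfrac R2ab(a+b)\gamma e^{w(x)}
\]
of $(x,a,b)$ has a local maximum there.

Let $M_0=I-aD_xE$ and $M_1=I+bD_xE$. Since $|Dw|^2+\|D^2w\|\le C\rho^{-4}$, the inequality $D_x^2\Xi\le0$ gives
\[
N:=\sum p_iM_i^TA_iM_i\le\bar N:=A+C\rho^{-4}ab\,I .
\]
Because $p_0a=p_1b$, we have $\sum p_i\log\det M_i\ge-Cnab$. By \eqref{den},
\[
\log\det A-\sum p_i\log\det A_i\le C(p_0a^\alpha+p_1b^\alpha)\le Ca^\alpha .
\]
Lemma \ref{schur} now yields $\bar N(E,E)-N(E,E)\le Ca^\alpha+Cn\rho^{-4}ab$. Replacing $M_i$ by $I$ changes $N$ by $O(a)$. Hence
\begin{equation}\label{upper}
X:=A(E,E)-\sum p_iA_i(E,E)\le Ca^\alpha+Cn\rho^{-4}ab .
\end{equation}

\emph{Step 4: moving the points along the line.} Consider the three variations
\[
(x,a+t,b),\qquad (x,a,b+t),\qquad (x+tE,a+t,b-t).
\]
Changing $E$ by $\dot E$ changes $\Xi$ by $ab\,\dot E\cdot(Du(x+bE)-Du(x-aE))+O(r^3|\dot E|^2)$. Therefore freezing $E$ and $w$ changes $\p_t^2\Xi$ at $t=0$ by $O(\rho^{-4}r^2)$ in each variation. With $E$ frozen, each variation moves just one of the three points. Let $P(a,b)=\frac R2e^{w}ab(a+b)\gamma$, with $w$ frozen. Then each of
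\[
bA_0(E,E)-P_{aa},\quad aA_1(E,E)-P_{bb},\quad -rA(E,E)-(\p_a-\p_b)^2P
\]
is at most $C\rho^{-4}r^2$. Adding them, we get
\[
rX\ge2\mathcal DP-C\rho^{-4}r^2,\qquad \mathcal D:=\p_a\p_b-\p_a^2-\p_b^2 .
\]
With $r=a+b$, a direct computation gives $\mathcal D(abr)=0$ and
\begin{align*}
-\mathcal D\big(abr(a^\alpha+b^\alpha)\big)&=\alpha\big[(1+\alpha)r(a^{\alpha-1}b+b^{\alpha-1}a)-a^{1+\alpha}-b^{1+\alpha}\big]\\
&\ge\alpha^2ra^{\alpha-1}b .
\end{align*}
Hence $X\ge c\theta(a/t_0)^\alpha b/a-C\rho^{-4}b$. Combine this with \eqref{upper} and divide by $(a/t_0)^\alpha b/a$. Since $a\le\min\{b,t_0\}$, we obtain
\[
c\theta\le t_0^\alpha+n\rho^{-4}t_0^2+\rho^{-4}t_0\le C\rho .
\]
This is false for large $n$, and the claim follows.
\end{proof}

\begin{proof}[Proof of \eqref{close}]
By \eqref{B}, hypothesis \eqref{hyp} holds with $\eta=C$. Lemma \ref{three} then gives $A\le(1+C\theta)\tilde A$ on $(Dh)^\perp$. So all but at most one of the eigenvalues $\mu_i$ of $\tilde A^{-1}A$ are bounded by $1+C\theta$. Since $\mu_i\approx1$ and $\sum\log\mu_i=O(1)$, it follows that $\sum|\mu_i-1|\le C\theta n$. Hence $\cT=\tilde\cT+O(\theta)$.

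Now apply Lemma \ref{normal} to both $u$ and $\tilde u$, with $T_0=\tilde\cT(z)$. It shows that \eqref{hyp} holds with $\eta=C\theta$. A second application of Lemma \ref{three} gives $A\le(1+C\theta)\tilde A$. The dual inequality, together with Lemmas \ref{grad} and \ref{osc}, gives $A\ge(1-C\theta)\tilde A$. This proves \eqref{close}, and with it Lemma \ref{key}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

It remains to treat very small distances, where a power of $n$ may be lost. We use two classical computations for smooth convex solutions of $\det D^2w=1$. The first is Pogorelov's estimate \cite{P}: if $w=0$ on the boundary of the domain, then $|w|\,\|D^2w\|\le Cn\sup|Dw|^2$ with an absolute constant $C$. The second is Calabi's inequality \cite{Ca}: the function $S=w^{ij}w^{kl}w^{pq}w_{ikp}w_{jlq}$ satisfies $w^{ij}S_{ij}\ge S^2/(2n)$.

\begin{lemma}\label{PC}
Let $w$ be a smooth convex solution of $\det D^2w=1$ in $B_{c_0}$, with $c_0|x|^2-\eps\le w\le c_0^{-1}|x|^2+\eps$. If $\eps$ is small depending on $c_0$, then $\|D^3w\|\le Cn^3$ in $B_c$, where $c,C$ depend only on $c_0$.
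\end{lemma}

\begin{proof}
Pogorelov's estimate on a sub-level set gives $D^2w\le CnI$ in a ball $B_c$. The Legendre transform of $w$ satisfies the same hypotheses with a smaller $c_0$. So $D^2w\ge(Cn)^{-1}I$ in a smaller ball $B_c$. At the maximum of $(c^2-|x|^2)^2S$, Calabi's inequality bounds this function by $Cn^3$. Finally $\|D^3w\|\le(Cn)^{3/2}S^{1/2}$.
\end{proof}

\begin{lemma}\label{micro}
Let $\beta_1=\alpha/(3+\alpha)$. Then $\|A-A'\|\le Cn^3|x-x'|^{\beta_1}$ for all $x,x'\in\bom$.
\end{lemma}

\begin{proof}
We first work at a boundary point. By \eqref{B}, after an affine change of bounded distortion we may assume that this point is $0$, with $u(0)=0$, $Du(0)=0$ and $D^2u(0)=I$. The inner normals of the two domains at $0$ then agree, and we take them to be $e_n$.

For $r\le c$, let $D^+=\{x\in\Om:u<r^2,\ x_n>d\}$. Here $d=Cr^2$ is chosen so that $\overline{D^+}\subset\Om$. We have $u_n>0$ in $\Om$, and $u_n\le Cr^2$ on the flat part of $\p D^+$. Let $D$ be the domain obtained by doubling $D^+$ across $\{x_n=d\}$. It is convex, because $u_n>0$. Let $w$ be the convex solution of
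\[
\det D^2w=1\ \text{ in }D,\qquad w=r^2\ \text{ on }\p D .
\]
It is smooth in $D$ and even in $x_n-d$. In $D^+$ we have $|\log\det D^2u|\le Cr^\alpha$. The comparison principle, with the above Neumann inequalities on the flat part, gives
\[
(1+Cr^\alpha)(w-r^2)+Cr^2(x_n-Cr)\le u-r^2\le(1-Cr^\alpha)(w-r^2)\quad\text{in }D^+ .
\]
Reflection in the strip $\{0<x_n<d\}$ changes $u$ by $O(r^3)$. Hence $|u-w|\le Cr^{2+\alpha}$ in $\Om\cap B_{cr}$. Lemma \ref{PC} applies to $r^{-2}w(rx)$ and gives $\|D^3w\|\le Cn^3/r$ in $B_{cr}$. At a point whose distance to $\pom$ exceeds $Cr$, the same conclusions hold with $D$ a sub-level set and no reflection.

Given $x\in\bom$ and $t\le c$, use one of these two constructions with $r\approx t^{3/(3+\alpha)}$. Taylor's formula for $w$ provides a quadratic polynomial $P_{x,t}$ with
\[
|u-P_{x,t}|\le Cr^{2+\alpha}+Cn^3t^3/r\le Cn^3t^{2+\beta_1}\quad\text{in }\Om\cap B_t(x).
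\]
The set $\Om\cap B_t(x)$ contains a ball of radius $ct$. A quadratic polynomial bounded by $M$ on such a ball has Hessian of norm at most $CM/t^2$. Summing over dyadic scales, we get $\|D^2u(x)-D^2P_{x,t}\|\le Cn^3t^{\beta_1}$. The lemma follows by comparing $P_{x,2t}$ with $P_{x',t}$ for $t=|x-x'|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The two-sided bound on $D^2u$ is contained in Lemma \ref{key}. Let $t=|x-x'|\le1$. If $t\le n^{-6/\beta_1}$, then Lemma \ref{micro} gives $\|A-A'\|\le Ct^{\beta_1/2}$. Otherwise $n^{-\alpha/1920}\le t^{\alpha\beta_1/11520}$, and we use Lemma \ref{key}. Since $\beta_1\ge\alpha/4$, in both cases $\|A-A'\|\le Ct^\beta$.
\end{proof}

\section{Proof of Theorem \ref{examples}}\label{s8}

(i) The uniform measure on $B_{\sqrt2}\subset\R^n$ is the projection of the uniform measure on the sphere of radius $\sqrt2$ in $\R^{n+2}$. The first eigenvalue of this sphere is $(n+1)/2$. Hence the variance of $y_1=\p_1u$ is at most $\frac2{n+1}\sup\|D^2u\|^2$. On the other hand, the density of $y_1$ is even and constant on $[-1,1]$, so its variance is at least $1/3$.

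(ii) Write points as $(x,z)\in\R^2\times\R^{n-2}$, and let $S$ exchange $x_1$ and $x_2$. Let $\mathcal C$ be the convex cone $\{x_1\ge|z|\}$. Put
\[
h=\tfrac12(|x|^2+|z|^2)+17\dist^2(\cdot,\mathcal C)-1,\qquad h^*=h\circ S .
\]
Then $I\le D^2h\le35I$. We have $\Om=\{|z|<\phi(x)\}$ and $\Om^*=\{|z|<\phi^*(x)\}$. Here $\phi$ is strictly concave and independent of $n$, and $\phi^*=\phi\circ S$.

Suppose that $D^2u\le LI$ along a sequence $n\to\infty$. By uniqueness $Dv=S\circ Du\circ S$, so $D^2u\ge L^{-1}I$ as well. By symmetry $u=U_n(x,r)$ with $r=|z|$, and
\[
(\p_rU_n/r)^{n-3}\det D^2U_n=1 .
\]
Hence $\p_rU_n/r\to1$ uniformly. Up to constants, a subsequence of $U_n$ converges to a function $w(x)+\frac12r^2$, with $L^{-1}I\le D^2w\le LI$. The limit map $(x,r)\mapsto(Dw(x),r)$ sends $\{|r|<\phi\}$ onto $\{|r|<\phi^*\}$. Therefore
\begin{equation}\label{eik}
\phi^*(Dw(x))=\phi(x).
\end{equation}

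We exhibit a characteristic of \eqref{eik} along which the obliqueness is lost. For $0<x_1<r$ we have $h=H+\frac12x_2^2-1$, where $H=\frac12(x_1^2+r^2+17(r-x_1)^2)$. For $0<t\le1$ put
\[
x_1=\frac{45t^7-28t^{10}}{\sqrt{315}},\qquad r=\frac{60t^7-42t^{10}}{\sqrt{315}},\qquad x_2=-\sqrt{2-2H(x_1,r)} .
\]
For $t<1$ one checks that $t\dot x_1=H_r>0$ and $t\dot r=-2H_{x_1}>0$. Thus $H$ increases from $0$ to its value $1$ at $t=1$. Along the curve, $\phi(x)=r$ and $D\phi=-(H_{x_1},x_2)/H_r$. With $y=Sx$ and $k=H_r^2/(t|x_2|)>0$, we obtain
\[
\dot x=kD\phi^*(y),\qquad \dot y=kD\phi(x).
\]

Let $w^*$ be the Legendre transform of $w$, and let $F(t)=w(x)+w^*(y)-x\cdot y\ge0$. By concavity and \eqref{eik},
\[
\dot F\ge k\big[\phi^*(Dw(x))-\phi^*(y)+\phi(Dw^*(y))-\phi(x)\big]=0 .
\]
At $t=1$ we have $D\phi=0$, so $x$ and $y$ are the maximum points of $\phi$ and $\phi^*$. Then \eqref{eik} forces $y=Dw(x)$, that is $F(1)=0$. Hence $F\equiv0$, and $y=Dw(x)$ along the whole curve. It follows that
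\[
2\dot x_1\dot x_2=\dot x\cdot\dot y\ge L^{-1}|\dot x|^2 .
\]
But $\dot x_2/\dot x_1=H_{x_1}/x_2\to0$ as $t\to0$, a contradiction. \qed

\begin{remark}
As in \cite{C96}, our exponent $\beta$ is smaller than $\alpha$, and we have not tried to optimise it. We do not know the best dimension-free exponent. Nor do we know whether the Lipschitz condition on $D^2h$ in \eqref{dom} can be replaced by an arbitrary modulus of continuity. By Theorem \ref{examples}(ii), it cannot be omitted.
\end{remark}

\end{document}
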